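\documentclass[12pt]{amsproc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Sharp wave estimates for the Grushin operator]
{Sharp $L^p$ estimates for the wave equation associated to the Grushin operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=-\Delta_x-|x|^2\Delta_u$ on $\R^n\times\R^m$. We determine all $\alpha\ge0$ and $1\le p\le\infty$ for which $(1+G)^{-\alpha/2}e^{i\sqrt G}$ is bounded on $L^p$. The critical index is $(n+m-1)|\frac1p-\frac12|$. For $p\neq2$ it is attained precisely when $n\ge2$ and $1<p<\infty$. In particular, for $m=1$ and $1<p<\infty$, the operator $\sin\sqrt G/\sqrt G$ is bounded on $L^p(\R^{n+1})$ if and only if $|\frac1p-\frac12|\le\frac1n$.
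\end{abstract}

\maketitle

\section{Introduction}

Solutions of the wave equation on $\R^d$ lose derivatives in $L^p$ when $p\ne2$. Miyachi \cite{Mi} and Peral \cite{Pe} found the exact loss: for $1<p<\infty$ the operator $(1-\Delta)^{-\alpha/2}e^{i\sqrt{-\Delta}}$ is bounded on $L^p(\R^d)$ if and only if
$$\alpha\ge\alpha_p:=(d-1)\Big|\frac1p-\frac12\Big|.$$
Seeger, Sogge and Stein \cite{SSS} extended this estimate to elliptic operators on compact manifolds.

Much less is known in the subelliptic case. With $d$ the topological dimension, M\"uller and Stein \cite{MSt} proved the estimate on the Heisenberg group for $\alpha>\alpha_p$. M\"uller and Seeger \cite{MSe} reached $\alpha=\alpha_p$, for $1<p<\infty$, on groups of Heisenberg type, and Martini and M\"uller \cite{MM2} treated $\alpha>\alpha_p$ on M\'etivier groups. By work of Martini, M\"uller and Nicolussi Golo \cite{MMN}, the index $\alpha_p$ cannot be lowered for any sublaplacian.

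This article concerns the Grushin operator
$$G=-\Delta_x-|x|^2\Delta_u,\qquad (x,u)\in\R^n\times\R^m,\qquad d=n+m,$$
where $n,m\geq1$. For $n=m=1$, Meyer \cite{Me} proved the wave estimate for $\alpha>\alpha_p$ and data supported in a fixed strip $|x|\le C$. He conjectured that $\alpha_p$ is the right index for $m=1$ and every $n$. For $m=1$ and $n\ge2$, Jotsaroop and Thangavelu \cite{JT} showed, with no condition on the support, that $\sin\sqrt G/\sqrt G$ is bounded on $L^p$, $1<p<\infty$, when $|\frac1p-\frac12|<\frac1{n+2}$. They expected that $n+2$ could be replaced by $n$. The best global result known to us comes from the sharp multiplier theorems of Martini and Sikora \cite{MSi} and of Martini and M\"uller \cite{MM1}. Applied to dyadic pieces of the propagator, these give $\alpha>d|\frac1p-\frac12|$, which in the above problem means $|\frac1p-\frac12|<\frac1{n+1}$.

As in these works we take the Fourier transform in $u$. If $f^\mu(x)=\int f(x,u)e^{-i\mu\cdot u}du$, then for bounded $F$
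$$F(G)f(x,u)=(2\pi)^{-m}\int_{\R^m}e^{i\mu\cdot u}F(H_{|\mu|})f^\mu(x)\,d\mu,$$
where $H_\rho=-\Delta+\rho^2|x|^2$ is the scaled Hermite operator. Our idea is to expand the data in Gaussians adapted to $H_{|\mu|}$. The Hermite group moves them along circles without changing their shape, so the caustics of the wave equation never enter the estimates.

The initial value problem
$$\partial_s^2v+Gv=0,\qquad v|_{s=0}=0,\qquad\partial_sv|_{s=0}=f$$
is solved by $v=G^{-1/2}\sin(s\sqrt G)f$, and the dilations $(x,u)\mapsto(sx,s^2u)$ reduce its study to $s=1$. We say that an operator is bounded on $L^p$ if it satisfies the $L^p$ estimate on $L^2\cap L^p$.

\begin{thm}\label{A}
Let $m=1$, $n\ge1$ and $1<p<\infty$. Then $\sin\sqrt G/\sqrt G$ is bounded on $L^p(\R^{n+1})$ if and only if $|\frac1p-\frac12|\le\frac1n$. It is bounded on $L^1$, or on $L^\infty$, if and only if $n=1$.
\end{thm}

We obtain this from a result on a wider class of oscillating multipliers. Let $\alpha\ge0$ and let $F\in C^\infty([0,\infty))$ satisfy, for $\sigma\ge1$,
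\begin{equation}\label{F}
F(\sigma)=\sigma^{-\alpha}\big(q_+(\sigma)e^{i\sigma}+q_-(\sigma)e^{-i\sigma}\big),\qquad |q_\pm^{(j)}(\sigma)|\le C_j\sigma^{-j}\quad(j\geq0).
\end{equation}
Assume also that the limits $c_\pm=\lim_{\sigma\to\infty}q_\pm(\sigma)$ exist and are not both zero. Examples are $(1+\sigma^2)^{-\alpha/2}e^{i\sigma}$, $(1+\sigma^2)^{-\alpha/2}\cos\sigma$, and the Bessel multipliers $\sigma^{1/2-\alpha}J_{\alpha-1/2}(\sigma)$ studied in \cite{JT}. The function $\sin\sigma/\sigma$, with $\alpha=1$, gives Theorem \ref{A}.

\begin{thm}\label{B}
Let $n,m\ge1$, $1\le p\le\infty$ and $p\ne2$. Then $F(\sqrt G)$ is bounded on $L^p(\R^d)$ if and only if either
\begin{enumerate}
\item[(a)] $\alpha>\alpha_p$, or
\item[(b)] $\alpha=\alpha_p$, $n\ge2$ and $1<p<\infty$.
\end{enumerate}
\end{thm}

Part (a) proves Meyer's conjecture and removes the support condition from his theorem. Part (b) is the exact analogue of the Miyachi--Peral estimate. For $n=1$ that analogue is false for every $p\neq2$.

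Fix an even real $\chi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $\chi(\sigma)=\chi_0(\sigma)-\chi_0(2\sigma)$. For $\lambda\in\{4,8,16,\dots\}$ put
$$T_\lambda=\chi(\sqrt G/\lambda)e^{-i\sqrt G}.$$
The positive part of Theorem \ref{B} follows by interpolation from the next result, in which $H^1(\R^n)$ is the Euclidean Hardy space.

\begin{thm}\label{C}
{\rm(i)} We have $\|T_\lambda\|_{1\to1}\le C\lambda^{\frac{d-1}2}$ if $n\ge2$, and $\|T_\lambda\|_{1\to1}\le C\lambda^{\frac{d-1}2}\log\lambda$ if $n=1$.

{\rm(ii)} If $n\ge2$, then
$$\sum_\lambda\lambda^{-\frac{d-1}2}\|T_\lambda f\|_1\le C\int_{\R^m}\|f(\cdot,u)\|_{H^1(\R^n)}\,du.$$
\end{thm}

We prove Theorem \ref{C} in Section 2, and the two halves of Theorem \ref{B} in Sections 3 and 4.

We end the introduction with two remarks. First, several tools are borrowed. The subordination of the wave group to the Schr\"odinger group, followed by a splitting according to the size of $|\mu|/\lambda$, is from \cite{MSe}. Gaussian wave packets go back to C\'ordoba and Fefferman \cite{CF}, and complex phases were used to pass through subelliptic caustics in \cite{MM2}. For small $|\mu|/\lambda$ we use the method of \cite{SSS}, after a rescaling for large $|x|$ of the kind proposed in \cite{Me}. Second, here is why $n=1$ is exceptional. The frequencies $|\mu|\approx k\lambda$ contribute $\lambda^{(d-1)/2}k^{(1-n)/2}$ to $\|T_\lambda\|_{1\to1}$. When $n=1$ all dyadic $k$ contribute equally, and they do so on essentially disjoint sets. We shall see that the endpoint estimate would then force a false Littlewood--Paley inequality on the line.

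\section{$L^1$ estimates for $T_\lambda$}

We write $\jb v=(1+|v|^2)^{1/2}$, and $N$ denotes an arbitrarily large integer. The dot product on $\C^n$ is bilinear. We fix $\tilde\chi\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$.

\subsection{Reduction to the Hermite group}

We need two lemmas. The first is standard.

\begin{lem}\label{smooth}
There is a continuous seminorm $\|\cdot\|_*$ on $\mathcal S(\R)$ such that, for all $\lambda>0$ and $1\le p\le\infty$,
$$\|\phi(G/\lambda^2)\|_{p\to p}+\lambda^{-1}\|\phi(G/\lambda^2)\partial_{x_j}\|_{p\to p}\le\|\phi\|_*.$$
\end{lem}

\begin{proof}
By dilation we may take $\lambda=1$. The fields $\partial_{x_j}$ and $x_j\partial_{u_l}$ generate a stratified group which acts on $\R^d$ by measure preserving maps. The resulting representation $\pi$ sends the sublaplacian $\mathcal L$ to $G$; see \cite[Section 2]{MSi}. By Hulanicki's theorem \cite{Hu} the convolution kernel of $\phi(\mathcal L)$ is a Schwartz function, and by the closed graph theorem it depends continuously on $\phi$. The operators $\phi(G)$ and $\phi(G)\partial_{x_j}$ are the images under $\pi$ of this kernel and of one of its invariant derivatives. Their norms are at most the $L^1$ norms of these functions.
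\end{proof}

The lemma applies to $\phi(\sqrt G/\lambda)$ whenever $\phi\in C_c^\infty([0,\infty))$ is constant near $0$. Next comes the subordination formula of \cite[Section 4]{MSe}.

\begin{lem}\label{sub}
Let $\phi$ be smooth and supported in $[1/A,A]$. For $\lambda\ge1$ and $E\ge0$,
\begin{gather*}
\phi(\sqrt E/\lambda)e^{-i\sqrt E}=U_\lambda(E)+e_\lambda(E/\lambda^2),\\
U_\lambda(E)=\lambda^{1/2}\int b_\lambda(s)e^{-\frac{i\lambda}{2s}}e^{-\frac{isE}{2\lambda}}\,ds.
\end{gather*}
Here $e_\lambda=O(\lambda^{-N})$ in $\mathcal S(\R)$, the function $b_\lambda$ is supported in $[\frac1{2A},2A]$, and
$$b_\lambda(s)=(2\pi)^{-1/2}e^{i\pi/4}s^{-3/2}\phi(1/s)+O(\lambda^{-1})\quad\text{in }C^\infty.$$
The bounds are uniform for $\phi$ in a bounded subset of $C^\infty$.
\end{lem}

\begin{proof}
Fourier inversion in the variable $E/\lambda^2$ shows that the left side is
$$\frac\lambda{2\pi}\int e^{-\frac{isE}{2\lambda}}\int\sigma\phi(\sigma)e^{i\lambda(s\sigma^2/2-\sigma)}\,d\sigma\,ds.$$
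Insert a smooth cutoff in $s$, supported in $[\frac1{2A},2A]$ and equal to $1$ on $[\frac2{3A},\frac{3A}2]$. Outside the latter interval $|s\sigma-1|\gtrsim\jb s$, so the inner integral and its derivatives are $O((\lambda\jb s)^{-N})$. This gives $e_\lambda$. In the main term write $\frac{s\sigma^2}2-\sigma=\frac s2(\sigma-\frac1s)^2-\frac1{2s}$ and apply stationary phase in $\sigma$.
\end{proof}

In particular $U_\lambda$ is bounded uniformly in $\lambda$. With $S_\rho(\theta)=e^{-i\theta H_\rho/(2\rho)}$, the substitution $\theta=s\rho/\lambda$ gives
\begin{equation}\label{Utheta}
U_\lambda(H_\rho)=\frac{\lambda^{3/2}}\rho\int b_\lambda\Big(\frac{\lambda\theta}\rho\Big)e^{-\frac{i\rho}{2\theta}}S_\rho(\theta)\,d\theta.
\end{equation}
We use three forms of Mehler's formula (see \cite{Fo}). For $\theta\notin\pi\Z$ the kernel of $S_\rho(\theta)$ is
\begin{equation}\label{M1}
\epsilon(\theta)\Big(\frac\rho{2\pi|\sin\theta|}\Big)^{\frac n2}\exp\Big(i\rho\,\frac{(|x|^2+|y|^2)\cos\theta-2x\cdot y}{2\sin\theta}\Big),
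\end{equation}
where $\epsilon$ is unimodular and constant on each interval $(j\pi,(j+1)\pi)$. For $|\theta|<\pi/2$ the Fourier transform of $S_\rho(\theta)a$ at $\xi$ is
\begin{equation}\label{M2}
(\cos\theta)^{-\frac n2}\int a(y)\exp\Big(-i\,\frac{y\cdot\xi}{\cos\theta}-i\,\frac{|\xi|^2+\rho^2|y|^2}{2\rho}\tan\theta\Big)dy.
\end{equation}
Finally, for $\zeta=z+i\eta\in\C^n$ let
$$\Psi(x,\zeta)=\eta\cdot\Big(x-\frac z2\Big)+\frac i2|x-z|^2=\frac i2|x|^2-i\zeta\cdot x+\frac i4(\zeta\cdot\zeta+|\zeta|^2).$$
Then for all real $\theta$, as differentiation in $\theta$ confirms,
\begin{equation}\label{M3}
S_\rho(\theta)e^{i\rho\Psi(\cdot,\zeta)}=e^{-in\theta/2}e^{i\rho\Psi(\cdot,\zeta_\theta)},\qquad\zeta_\theta=z_\theta+i\eta_\theta:=e^{-i\theta}\zeta.
\end{equation}

In the rest of this section $U_\lambda$ corresponds to $\phi=\chi$ and $A=2$. Let $\hat g_\lambda(\mu)=\chi_0(|\mu|/4\lambda^2)$, and for a function $a$ on $\R^n$ put $K_\lambda a=T_\lambda(a\otimes g_\lambda)$. Since $H_\rho\ge\rho$, we have $\chi(\sqrt{H_\rho}/\lambda)=0$ for $\rho\ge4\lambda^2$. Therefore
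\begin{equation}\label{TK}
T_\lambda f(x,u)=\int_{\R^m}K_\lambda[f(\cdot,v)](x,u-v)\,dv.
\end{equation}
Let $k_0<1$ be a small power of $2$, to be fixed in Subsection 2.3. For dyadic $k$ with $k_0<k\le4\lambda$ define
$$K_{\lambda,k}a(x,u)=(2\pi)^{-m}\int e^{i\mu\cdot u}\chi\Big(\frac{|\mu|}{k\lambda}\Big)U_\lambda(H_{|\mu|})a(x)\,d\mu,$$
and define $K_{\lambda,k_0}$ in the same way with $\chi_0$ in place of $\chi$. By Lemmas \ref{smooth} and \ref{sub},
\begin{equation}\label{dec}
\Big\|K_\lambda a-\sum_{k_0\le k\le4\lambda}K_{\lambda,k}a\Big\|_1\lesssim\lambda^{-N}\|a\|_1.
\end{equation}

\begin{prop}\label{key}
Let $a\in L^2(\R^n)$ be supported in a ball $B(z,r)$ with $r\le r_k:=(\lambda(1+k))^{-1/2}$. Then
\begin{equation}\label{key1}
\|K_{\lambda,k}a\|_1\le C\lambda^{\frac{d-1}2}k^{\frac{1-n}2}\|a\|_1.
\end{equation}
If $n\ge2$ and $\delta=1/(d+1)$, then also
\begin{equation}\label{key2}
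\|K_{\lambda,k}a\|_1\le C\lambda^{\frac{d-1}2}k^{\frac{1-n}2}(\lambda r)^{-\delta}r^{\frac n2}\|a\|_2.
\end{equation}
The constant does not depend on $z,r,k,\lambda$.
\end{prop}

We first deduce Theorem \ref{C} from the proposition. Cutting $a$ into small pieces, we see that \eqref{key1} holds with no condition on the support. Summing over $k$ and using \eqref{dec} and \eqref{TK}, we get (i).

Now let $n\ge2$ and let $a$ be an atom: it is supported in a ball of any radius $r$, has mean zero, and $|a|\le r^{-n}$. If $r>r_k$, we cut $a$ into $O((r/r_k)^n)$ disjoint pieces supported in balls of radius $r_k$, apply \eqref{key2} to each, and sum by the Cauchy--Schwarz inequality. In all cases
$$\|K_{\lambda,k}a\|_1\lesssim\lambda^{\frac{d-1}2}k^{-\frac12}\big((\lambda r)^{-\delta}+(k/\lambda)^{\delta/2}\big).$$
Summation over $k$ gives
$$\lambda^{-\frac{d-1}2}\|K_\lambda a\|_1\lesssim(\lambda r)^{-\delta}+\lambda^{-\delta/2}.$$
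On the other hand $a=\sum_j\partial_{x_j}a_j$, with $a_j$ bounded and compactly supported and $\|a_j\|_1\lesssim r$. Since $T_\lambda=T_\lambda\tilde\chi(\sqrt G/\lambda)$, part (i) and Lemma \ref{smooth} yield $\lambda^{-(d-1)/2}\|K_\lambda a\|_1\lesssim\lambda r$. Hence $\sum_\lambda\lambda^{-(d-1)/2}\|K_\lambda a\|_1\lesssim1$. As each $K_\lambda$ is bounded on $L^1$, the atomic decomposition of $H^1(\R^n)$ and \eqref{TK} give (ii).

It remains to prove Proposition \ref{key}. By density we may assume $a\in C_c^\infty$. In proving \eqref{key2} we may assume $\lambda r\ge1$, since otherwise it follows from \eqref{key1}.

\subsection{The case $k>k_0$}

Put $\Lambda=k\lambda$, $\rho=|\mu|$ and $t=\rho/\Lambda\in[\frac12,2]$. Fourier inversion applied to $a(y)e^{\rho|y-z|^2/2}$ gives
\begin{align*}
a(x)&=\Big(\frac\rho{2\pi}\Big)^n\int A(\rho,\eta)e^{-i\rho z\cdot\eta/2}e^{i\rho\Psi(x,z+i\eta)}\,d\eta,\\
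A(\rho,\eta)&=\int a(y)e^{\rho|y-z|^2/2-i\rho\eta\cdot(y-z)}\,dy.
\end{align*}
Write $\zeta=z+i\eta$. By \eqref{Utheta} and \eqref{M3},
\begin{equation}\label{rep}
K_{\lambda,k}a=C\lambda^{\frac32}\Lambda^{n-1}\iint e^{i\mu\cdot u}A(\rho,\eta)\int B_0(t,\theta)e^{i\rho\Phi}\,d\theta\,d\mu\,d\eta,
\end{equation}
where
$$B_0=\chi(t)t^{n-1}b_\lambda\Big(\frac\theta{kt}\Big)e^{-in\theta/2},\qquad\Phi=-\frac1{2\theta}-\frac{z\cdot\eta}2+\Psi(x,\zeta_\theta).$$
The amplitude $B_0$ is supported where $k/8\le\theta\le8k$, and all its derivatives are uniformly bounded. The phase does not depend on $\mu$, and
$$\im\Phi=\tfrac12|x-z_\theta|^2,\qquad\partial_\theta\Phi=\tfrac12(\theta^{-2}-|\zeta|^2)-\zeta_\theta\cdot(x-z_\theta).$$

We first integrate by parts in $\theta$. Let $\gamma=\Lambda^{1/2}(k^{-1}+|\zeta|)$, so that $\gamma\ge\frac12$ because $k\le4\lambda$. Set
$$\partial=\gamma^{-1}\partial_\theta,\quad D=\frac{\Lambda(\theta^{-2}-|\zeta|^2)}{2\gamma},\quad Z=\frac{\Lambda^{1/2}\zeta_\theta}\gamma,\quad W=\Lambda^{1/2}(x-z_\theta).$$
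Then $\partial e^{i\rho\Phi}=it(D-Z\cdot W)e^{i\rho\Phi}$, that is,
$$(1+iD)e^{i\rho\Phi}=(1+iZ\cdot W+t^{-1}\partial)e^{i\rho\Phi}.$$
We may therefore replace $B_0$ in \eqref{rep} by $B_N=L^NB_0$, where
$$LB=(1+iZ\cdot W-t^{-1}\partial)\frac B{1+iD}.$$
Now $|Z|\le1$, $\partial Z=-iZ/\gamma$ and $\partial W=-\im Z$. For $j\ge1$ we have $|\partial^jD|\lesssim\Lambda k^{-2-j}\gamma^{-1-j}\lesssim1$, since $\Lambda k^{-2}\le\gamma^2$. As $D,Z,W$ do not depend on $t$, it follows that
\begin{equation}\label{BN}
|\partial_t^jB_N|\le C_{j,N}\jb D^{-N}\jb W^N.
\end{equation}
Note that $|D|\approx\Lambda^{1/2}\big|\theta^{-1}-|\zeta|\big|$ for $k/8\le\theta\le8k$. This has two consequences. First, $\Lambda^{1/2}|\zeta|\lesssim\lambda^{1/2}+|D|$, so
\begin{equation}\label{RePhi}
\Lambda|\re\Phi|\lesssim\lambda+\Lambda|\zeta|^2+|W|^2\lesssim\lambda\jb D^2\jb W^2.
\end{equation}
Second,
\begin{equation}\label{theta}
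\int_{k/8}^{8k}\jb D^{-N}d\theta\lesssim k^2\Lambda^{-1/2}\jb{k\eta}^{-N}.
\end{equation}
For $k|\zeta|\le16$ this follows on taking $\theta^{-1}$ as the variable. For $k|\zeta|>16$ the integral is $O(k(\Lambda^{1/2}|\zeta|)^{-N})$, and we use $k\Lambda^{-1/2}\le2$.

Next we integrate in $\mu$. If $h$ is supported in $[\frac12,2]$ and $\tau\in\R$, the asymptotics of Bessel functions and integration by parts show that
$$\Big|\int_{\R^m}e^{i\mu\cdot u+i\tau|\mu|}h(|\mu|)\,d\mu\Big|\lesssim\|h\|_{C^{m+2}}\jb u^{-\frac{m-1}2}\jb{|u|-|\tau|}^{-m-2}.$$
The $L^1(du)$ norm of this integral is thus $O(\jb\tau^{(m-1)/2}\|h\|_{C^{m+2}})$. Define
\begin{align*}
\mathcal A(v,\xi)&=\frac1{2\pi}\int e^{-itv}\tilde\chi(t)A(\Lambda t,\xi/k)\,dt,\\
\mathcal N(\xi)&=\int|\mathcal A(v,\xi)|\jb{v/\lambda}^{\frac{m-1}2}dv.
\end{align*}
In \eqref{rep} substitute $A(\rho,\eta)=\int\mathcal A(v,k\eta)e^{itv}dv$. For fixed $x,\theta,\eta,v$, rescale $\mu$ by $\Lambda$ and use the above bound with $\tau=\Lambda\re\Phi+v$ and $h=B_Ne^{-t|W|^2/2}$. By \eqref{BN} and \eqref{RePhi}, the $L^1(du)$ norm of the $\mu$-integral is at most
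$$C_N\lambda^{\frac{m-1}2}\jb{v/\lambda}^{\frac{m-1}2}\jb D^{-N+m-1}e^{-|W|^2/8}.$$
Integration in $x$ contributes $\Lambda^{-n/2}$. We then use \eqref{theta} and put $\eta=\xi/k$. Since
$$\lambda^{\frac32}\Lambda^{n-1}\cdot\lambda^{\frac{m-1}2}\cdot\Lambda^{-\frac n2}\cdot k^2\Lambda^{-\frac12}\cdot k^{-n}=\lambda^{\frac{d-1}2}k^{\frac{1-n}2},$$
we arrive at
\begin{equation}\label{main}
\|K_{\lambda,k}a\|_1\le C_N\lambda^{\frac{d-1}2}k^{\frac{1-n}2}\int\jb\xi^{-N}\mathcal N(\xi)\,d\xi.
\end{equation}

It remains to estimate $\mathcal N$. We have
$$\mathcal A(v,\xi)=\int a(y)\phi_y\big(v+\lambda\xi\cdot(y-z)\big)\,dy,$$
where $2\pi\phi_y$ is the Fourier transform of $\tilde\chi(t)e^{t\Lambda|y-z|^2/2}$. Because $\Lambda r^2\le1$, the functions $\phi_y$ are bounded in $\mathcal S(\R)$. Hence $\mathcal N(\xi)\lesssim\jb\xi^{(m-1)/2}\|a\|_1$, which proves \eqref{key1}.

If $\lambda r\ge1$, split the integral defining $\mathcal N$ at $|v|=2\lambda r\jb\xi$. Using the decay of $\phi_y$ on the outer part and the Cauchy--Schwarz inequality on the inner part, we get
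$$\mathcal N(\xi)\lesssim(\lambda r)^{-1}\|a\|_1+\jb\xi^{\frac m2}(\lambda r)^{\frac12}\|\mathcal A(\cdot,\xi)\|_2.$$
Plancherel's theorem, first in $v$ and then in $\xi$, gives $\iint|\mathcal A|^2dv\,d\xi\lesssim\lambda^{-n}\|a\|_2^2$. The integral in \eqref{main} is therefore at most
$$C\big((\lambda r)^{-1}+(\lambda r)^{\frac{1-n}2}\big)r^{\frac n2}\|a\|_2,$$
and \eqref{key2} follows for $n\ge2$.

\subsection{The case $k=k_0$}

Here $r\le\lambda^{-1/2}$. To obtain bounds uniform in $z$ we rescale $u$. Let $\kappa=(1+|z|)^{-1}$ and $K(x,u)=\kappa^{-m}K_{\lambda,k_0}a(x,u/\kappa)$. This does not change the $L^1$ norm. For $y\in B(z,1)$ put $Y=\kappa y$. Then $(Y,\kappa)$ lies in the compact set
$$\mathcal P=\{(Y,\kappa):0\le\kappa\le1,\ 1-2\kappa\le|Y|\le1\}.$$
For $\Xi=(\xi,\nu)\in\R^n\times\R^m$ and $\tau>0$ write
$$\Omega=|\xi|^2+|Y|^2|\nu|^2,\qquad\theta=\kappa|\nu|/\tau.$$
On $\mathcal P$ we have $\Omega+\kappa^2|\nu|^2\approx|\Xi|^2$. Formula \eqref{M2} and the substitution $s=1/\tau$ give
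\begin{align*}
\hat K(\Xi)&=\int a(y)e^{-iy\cdot\xi}J_y(\Xi/\lambda)\,dy,\\
J_y(\Xi)&=\lambda^{1/2}\chi_0\Big(\frac{\kappa|\nu|}{k_0}\Big)\int\tau^{-2}b_\lambda(1/\tau)(\cos\theta)^{-\frac n2}e^{-i\lambda\varphi(\Xi,\tau)}d\tau,\\
\varphi(\Xi,\tau)&=\frac\tau2+\frac\Omega{2\tau}\,\frac{\tan\theta}\theta+\frac{\kappa(Y\cdot\xi)|\nu|^2}{\tau^2}\,\frac{\sec\theta-1}{\theta^2}.
\end{align*}
On the support of the integrand, $\frac14\le\tau\le4$ and $\theta\le8k_0$. For $\theta<1$ the phase is smooth in $(Y,\kappa,\Xi,\tau)$ and homogeneous of degree one in $(\Xi,\tau)$. Since $\kappa|Y\cdot\xi||\nu|^2\le\theta\tau\Omega/2$,
\begin{equation}\label{convex}
\partial_\tau\varphi=\frac12-\frac\Omega{2\tau^2}(1+O(\theta)),\qquad\partial_\tau^2\varphi=\frac\Omega{\tau^3}(1+O(\theta)).
\end{equation}
So for a small constant $c>0$ and for $\Xi$ in the cone $\kappa|\nu|<c\sqrt\Omega$, there is a unique critical point $\tau_*\in(\frac12\sqrt\Omega,2\sqrt\Omega)$, and it is nondegenerate. Put
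$$\varphi_*(\Xi)=\varphi(\Xi,\tau_*)\,\chi_0\big(4\kappa^2|\nu|^2/(c^2\Omega)\big)$$
on this cone, and $\varphi_*=0$ elsewhere. This function is homogeneous of degree one in $\Xi$, and smooth in $(Y,\kappa,\Xi)\in\mathcal P\times(\R^d\setminus0)$.

Fix a dyadic $k_0\le c/32$, with $c$ small enough. If $\Omega\notin[\frac1{32},32]$, then \eqref{convex} gives $|\partial_\tau\varphi|\gtrsim1+\Omega\approx\jb\Xi^2$ on the support, and we integrate by parts in $\tau$. If $\Omega\in[\frac1{64},64]$, the cutoff in $\varphi_*$ equals $1$ on the support of $J_y$, and we use stationary phase with parameters \cite[Section 1.1]{So}. The result is
$$J_y=e^{-i\lambda\varphi_*}B_y+J_y'.$$
Here $B_y$ is bounded in $C^\infty$ and supported in a fixed annulus $C^{-1}\le|\Xi|\le C$, while $J_y'=O(\lambda^{-N})$ in $\mathcal S(\R^d)$. These bounds are uniform on $\mathcal P$. Up to an error of $L^1$ norm $O(\lambda^{-N}\|a\|_1)$, we thus have $K=\int a(y)\mathcal K_y\,dy$, where
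$$\mathcal K_y(X)=(2\pi)^{-d}\int e^{i(X\cdot\Xi-y\cdot\xi-\varphi_*(\Xi))}B_y(\Xi/\lambda)\,d\Xi,\qquad X\in\R^d.$$

Let $\omega$ run over a maximal $\lambda^{-1/2}$-separated subset of $S^{d-1}$, and put $X_\omega(y)=(y,0)+\nabla\varphi_*(\omega)$. Decompose the integral into sectors of aperture $\lambda^{-1/2}$ about the directions $\omega$. On each sector $\varphi_*(\Xi)-\nabla\varphi_*(\omega)\cdot\Xi$ can be absorbed in the amplitude, and we obtain the estimate of \cite{SSS} (see also \cite[Chapter IX, \S4]{St}):
\begin{equation}\label{sss}
|\mathcal K_y(X)|\lesssim\lambda^{\frac{d+1}2}\sum_\omega\big(1+\lambda|\omega\cdot(X-X_\omega(y))|+\lambda^{\frac12}|X-X_\omega(y)|\big)^{-N}.
\end{equation}
There are $O(\lambda^{(d-1)/2})$ terms, and each contributes $O(1)$ to the $L^1$ norm. This proves \eqref{key1}.

For \eqref{key2} let $\ell=(\lambda r)^\delta\ge1$, and for a large constant $C_1$ put
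$$\mathcal E=\bigcup_\omega\big\{X:|\omega\cdot(X-X_\omega(z))|\le C_1r,\ |X-X_\omega(z)|\le C_1\ell\lambda^{-1/2}\big\}.$$
Then $|\mathcal E|\lesssim r\ell^{d-1}$. For $y\in B(z,r)$ we have $|X_\omega(y)-X_\omega(z)|\lesssim r$, so off $\mathcal E$ every bracket in \eqref{sss} is at least $\ell$. Hence
$$\|K\|_{L^1(\R^d\setminus\mathcal E)}\lesssim\lambda^{\frac{d-1}2}\ell^{-1}\|a\|_1.$$
Moreover $\|K\|_2\lesssim\lambda^{m/2}\|a\|_2$ by Plancherel's theorem. Indeed, for $|\nu|\le C\lambda$ we use the boundedness of the function $U_\lambda$, and for $|\nu|>C\lambda$ only $J_y'$ contributes. Thus
$$\|K\|_{L^1(\mathcal E)}\lesssim(r\ell^{d-1}\lambda^m)^{\frac12}\|a\|_2=\lambda^{\frac{d-1}2}\ell^{\frac{d-1}2}(\lambda r)^{\frac{1-n}2}r^{\frac n2}\|a\|_2.$$
For $n\ge2$ our choice of $\delta$ gives $\ell^{(d-1)/2}(\lambda r)^{(1-n)/2}\le(\lambda r)^{-\delta}$. This completes the proof of Proposition \ref{key}, and so of Theorem \ref{C}.

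\section{The $L^p$ boundedness of $F(\sqrt G)$}

We now show that (a) and (b) in Theorem \ref{B} are sufficient. Only \eqref{F} is needed here, not the limits $c_\pm$. By duality we may assume $1\le p<2$.

The low frequencies give
$$F(\sigma)\chi_0(\sigma/2)=F(0)\chi_0(\sigma/2)+\sum_{j\le1}(F(\sigma)-F(0))\chi(2^{-j}\sigma).$$
By Lemma \ref{smooth} the $j$-th term defines an operator of norm $O(2^j)$ on $L^p$, so this part is bounded. The rest of $F(\sqrt G)f$ is
\begin{equation}\label{sum}
\sum_{\lambda\ge4}\lambda^{-\alpha}\Big(F_\lambda^-(\sqrt G/\lambda)T_\lambda f+F_\lambda^+(\sqrt G/\lambda)\overline{T_\lambda\bar f}\Big),
\end{equation}
where the functions $F_\lambda^\pm(\sigma)=\sigma^{-\alpha}q_\pm(\lambda\sigma)\tilde\chi(\sigma)$ are bounded in $C_c^\infty(\frac14,4)$. Theorem \ref{C}(i), interpolated with the $L^2$ bound, gives $\|T_\lambda\|_{p\to p}\lesssim\lambda^{\alpha_p}\log\lambda$. So \eqref{sum} converges in operator norm when $\alpha>\alpha_p$.

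Suppose now that $n\ge2$, $1<p<2$ and $\alpha=\alpha_p$. Let $\frac1p=1-\frac\vartheta2$. By \cite{FS} we have $[H^1(\R^n),L^2(\R^n)]_\vartheta=L^p(\R^n)$, and therefore, by \cite[Theorem 5.1.2]{BL},
$$\big[L^1(\R^m;H^1(\R^n)),L^2(\R^d)\big]_\vartheta=L^p(\R^d).$$
Interpolating Theorem \ref{C}(ii) with $\sum_\lambda\|T_\lambda f\|_2^2\lesssim\|f\|_2^2$, we get
$$\sum_\lambda\lambda^{-p\alpha_p}\|T_\lambda f\|_p^p\lesssim\|f\|_p^p.$$
The maps $(f_\lambda)\mapsto\sum_\lambda F_\lambda^\pm(\sqrt G/\lambda)f_\lambda$ are bounded from $\ell^1(L^1)$ to $L^1$ by Lemma \ref{smooth}, and from $\ell^2(L^2)$ to $L^2$ by the spectral theorem. Hence they are bounded from $\ell^p(L^p)$ to $L^p$. It follows that \eqref{sum} has $L^p$ norm $O(\|f\|_p)$.

\section{The sharpness of the conditions on $\alpha$}

We test $F(\sqrt G)$ on functions concentrated at the origin and compute the resulting wave near its front. Let $\psi\in C_c^\infty(\R^n)$ and $\beta\in C_c^\infty(0,\infty)$ be real valued, let $\hat g(\mu)=\beta(|\mu|)$, and put
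$$f_\lambda(x,u)=\psi(\lambda x)g(\lambda u).$$
Then $f_\lambda$ is real and $\|f_\lambda\|_p=\lambda^{-d/p}\|\psi\|_p\|g\|_p$.

For $0<|x|<1$ let $\Phi_x(\theta)=\frac12(|x|^2\cot\theta-\theta^{-1})$. Its positive critical points form the finite set
$$\Theta(x)=\{\theta>0:|\sin\theta|=\theta|x|\},$$
and at such a point
$$-\Phi_x(\theta)=\upsilon(\theta):=\frac{2\theta-\sin2\theta}{4\theta^2}>0,\qquad\Phi_x''(\theta)=\frac{\cot\theta-\theta^{-1}}{\theta^2}.$$
Call $x$ \emph{regular} if all these critical points are nondegenerate and $\upsilon$ is injective on $\Theta(x)$. This excludes only countably many values of $r=|x|$. Indeed, away from the critical values of $|\sin\theta|/\theta$, the points of $\Theta(x)$ are nondegenerate and are locally smooth functions $\theta_i(r)$. The derivative of $\upsilon(\theta_i(r))$ is $-r\cot\theta_i$, whose square $\theta_i^{-2}-r^2$ is different for different $i$. So coincidences among the values $\upsilon(\theta_i(r))$ are isolated.

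For $\theta\in\Theta(x)$, with $x$ regular, define
\begin{align*}
w(\theta)&=\frac{\epsilon(\theta)e^{\frac{i\pi}4\sgn(\cot\theta-\theta^{-1})}}{\theta^{1/2}|\sin\theta|^{n/2}|\cot\theta-\theta^{-1}|^{1/2}\upsilon(\theta)^{(m-1)/2}},\\
h_{x,\theta}(v)&=\int_0^\infty e^{itv}t^{\frac{d-1}2-\alpha}\beta(t)\hat\psi\Big(\frac{tx}{\sin\theta}\Big)dt.
\end{align*}
The function $\epsilon$ of \eqref{M1} is multiplied here by a unimodular constant, which is fixed in Lemma \ref{far} below. Finally let
$$P_{x,\theta}=c_-w(\theta)h_{x,\theta}+c_+\overline{w(\theta)h_{x,\theta}}.$$
The two terms have their spectra in opposite half lines. Convolving with a suitable Schwartz function, we find
\begin{equation}\label{Ph}
|w(\theta)|\,\|h_{x,\theta}\|_p\le C_{\beta,c_\pm}\|P_{x,\theta}\|_p.
\end{equation}

\begin{prop}\label{nec}
Let $1\le p<2$ and suppose that $F(\sqrt G)$ is bounded on $L^p$. Then $\alpha\ge\alpha_p$. If $\alpha=\alpha_p$, then
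\begin{equation}\label{test}
\int_{|x|<1}\sum_{\theta\in\Theta(x)}\theta^{\alpha p}\upsilon(\theta)^{m-1}\|P_{x,\theta}\|_{L^p(\R)}^p\,dx\le C\|\psi\|_p^p\|g\|_p^p,
\end{equation}
with $C$ independent of $\psi$ and $\beta$.
\end{prop}

The inequality $\alpha\ge\alpha_p$ is the lower bound of \cite{MMN} in our setting. The new information is \eqref{test}. We first use it to finish the proof of Theorem \ref{B}. By duality it is enough to exclude $\alpha=\alpha_p$ when $n=1$ and $1\le p<2$, and when $p=1$ and $n$ is arbitrary.

\subsection{Failure of the endpoint estimate when $n=1$}

Here $\alpha p=m(1-\frac p2)$. Choose $\beta$ so that $\beta_1(t)=t^{m/2-\alpha}\beta(t)$ equals $1$ on $[\frac12,4]$. Choose $\gamma\in C_c^\infty(\frac34,\frac32)$ equal to $1$ near $1$, and write $D=-i\,d/dx$.

Let $k\ge16$ be dyadic and let $x\in(\frac1{8k},\frac1{4k})$ be regular. Every interval $(2j\pi,2j\pi+\frac\pi2)$ contained in $[k,2k]$ contains a solution of $\sin\theta=\theta x$, and there are $\gtrsim k$ such intervals. At these solutions $\frac18<\sin\theta<\frac12$. Hence $\cot\theta-\theta^{-1}\approx1$, $\upsilon(\theta)\approx k^{-1}$, and
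$$\theta^{\alpha p}\upsilon(\theta)^{m-1}|w(\theta)|^p\approx k^{1-p}.$$
Also $h_{x,\theta}(v)=2\pi\theta\,[\beta_1(\theta D)\psi](\theta v)$ and $\gamma(kD)=\gamma(kD)\beta_1(\theta D)$, so
$$\|h_{x,\theta}\|_p^p\gtrsim k^{p-1}\|\gamma(kD)\psi\|_p^p.$$
The intervals $(\frac1{8k},\frac1{4k})$ are disjoint and have length $\approx k^{-1}$. Thus \eqref{Ph} and \eqref{test} imply
\begin{equation}\label{false}
\sum_{k\ge16\text{ dyadic}}\|\gamma(kD)\psi\|_p^p\le C\|\psi\|_p^p.
\end{equation}
By linearity and density this holds for all complex $\psi\in L^p(\R)$.

Take $\psi(x)=\psi_0(x/M)\sum_ke^{ix/k}$, where $0\ne\hat\psi_0\in C_c^\infty$ and the sum runs over $L$ dyadic numbers $k\ge16$. For large $M$ the left side of \eqref{false} is at least $LM\|\psi_0\|_p^p$. As $M\to\infty$, the quotient $\|\psi\|_p^p/M$ tends to $\|\psi_0\|_p^p$ times the mean value of $|\sum_ke^{ix/k}|^p$, and this mean is at most $L^{p/2}$. So $L\le CL^{p/2}$ for every $L$, which is impossible since $p<2$.

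\subsection{Failure of the endpoint estimate when $p=1$}

Here $\alpha=\frac{d-1}2$. Fix $\psi$ with $\hat\psi(0)=1$ and take $\beta_J(t)=\chi_0(t)-\chi_0(Jt)$ for $t>0$, where $J\to\infty$. The corresponding functions $g$ are bounded in $L^1$.

For small $|x|$ the set $\Theta(x)$ has two points $\theta_1,\theta_2$ in $(\pi,2\pi)$. Since $\cot\theta-\theta^{-1}$ is the logarithmic derivative of $|\sin\theta|/\theta$, it has opposite signs at these points. Therefore $w(\theta_1)/w(\theta_2)$ is purely imaginary. By \eqref{test} and Fatou's lemma there is such a regular $x$ for which $P_{x,\theta_1}$ and $P_{x,\theta_2}$ stay bounded in $L^1(\R)$ along a sequence $J\to\infty$. Their weak$^*$ limit points are finite measures, so the limits of their Fourier transforms agree almost everywhere with continuous functions. These limits are
$$2\pi\chi_0(t)\hat\psi\Big(\frac{tx}{\sin\theta_i}\Big)\times\begin{cases}c_-w(\theta_i),&t>0,\\ c_+\overline{w(\theta_i)},&t<0.\end{cases}$$
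Continuity at $0$ gives $c_-w(\theta_i)=c_+\overline{w(\theta_i)}$ for $i=1,2$. As $w(\theta_1)/w(\theta_2)$ is purely imaginary and nonzero, this forces $c_+=c_-=0$, a contradiction.

\subsection{Proof of Proposition \ref{nec}}

We begin with the asymptotics of the wave.

\begin{lem}\label{far}
Let $\phi_\lambda$ be a bounded family in $C^\infty$, supported in a fixed compact subset of $(0,\infty)$ and converging uniformly to $\phi$ as $\lambda\to\infty$. Let $U_\lambda$ be associated to $\phi_\lambda$ by Lemma \ref{sub}. Let $x$ be regular, $\theta\in\Theta(x)$, $v\in\R$ and $|u|=\upsilon(\theta)+v/\lambda$. Then, for a suitable choice of the unimodular constant in $w$,
$$\lambda^{\frac{d-1}2}U_\lambda(G)f_\lambda(x,u)\longrightarrow c\,w(\theta)\int_0^\infty e^{itv}t^{\frac{d-1}2}\phi\Big(\frac t\theta\Big)\beta(t)\hat\psi\Big(\frac{tx}{\sin\theta}\Big)dt.$$
Both $c>0$ and the unimodular constant depend only on $n$ and $m$.
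\end{lem}

\begin{proof}
Write $|\mu|=\lambda t$. By \eqref{Utheta} and \eqref{M1}, $(U_\lambda(G)f_\lambda)^\mu(x)$ equals
$$(2\pi)^{-\frac n2}\lambda^{\frac{1-n}2-m}t^{\frac n2-1}\beta(t)\int\frac{\epsilon(\theta')}{|\sin\theta'|^{n/2}}\,b_\lambda\Big(\frac{\theta'}t\Big)I_\lambda(t,\theta')e^{i\lambda t\Phi_x(\theta')}d\theta',$$
where
$$I_\lambda(t,\theta')=\int\psi(y)\exp\Big(-\frac{it}{\sin\theta'}\Big(x\cdot y-\frac{|y|^2\cos\theta'}{2\lambda}\Big)\Big)dy.$$
The variables $t$ and $\theta'$ stay in fixed compact subsets of $(0,\infty)$. For large $\lambda$, the $y$-gradient of the expression in the inner bracket has size at least $|x|/2$ on the support of $\psi$. Hence $I_\lambda$ and its $\theta'$-derivatives are $O(|\sin\theta'|^N)$, uniformly in $\lambda$. Moreover $1/\Phi_x'$ is smooth near the positive multiples of $\pi$. Integration by parts shows that a small neighbourhood of these points contributes $O(\lambda^{-N})$.

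Elsewhere we apply stationary phase, noting that $I_\lambda\to\hat\psi(tx/\sin\theta')$ and using the limit of $b_\lambda$ given by Lemma \ref{sub}. Uniformly in $t$, we find that $\lambda^{\frac n2+m}(U_\lambda(G)f_\lambda)^\mu(x)$ is a nonzero constant times
$$t^{\frac n2}\beta(t)\sum_{\theta'\in\Theta(x)}w(\theta')\upsilon(\theta')^{\frac{m-1}2}\phi\Big(\frac t{\theta'}\Big)\hat\psi\Big(\frac{tx}{\sin\theta'}\Big)e^{-i\lambda t\upsilon(\theta')}+o(1).$$
Now integrate in $\mu$ in polar coordinates, using
$$\int_{S^{m-1}}e^{iR\omega_1}d\omega=\Big(\frac{2\pi}R\Big)^{\frac{m-1}2}\Big(2\cos\big(R-\tfrac{(m-1)\pi}4\big)+O(R^{-1})\Big)$$
with $R=\lambda t|u|$. We obtain integrals in $t$ with the phases $\lambda t(\pm|u|-\upsilon(\theta'))$. Since $x$ is regular, the Riemann--Lebesgue lemma removes all of them except the one with the plus sign and $\theta'=\theta$. That phase equals $tv$, and the lemma follows.
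\end{proof}

To prove the proposition let $\chi_M(\sigma)=\chi_0(\sigma/M)-\chi_0(M\sigma)$, where $M\ge2$. By Lemma \ref{smooth} the operators $\chi_M(\sqrt G/\lambda)$ are bounded on $L^p$ uniformly in $M$ and $\lambda$. So $V_\lambda=F(\sqrt G)\chi_M(\sqrt G/\lambda)f_\lambda$ satisfies
$$\|V_\lambda\|_p\le C\lambda^{-d/p}\|\psi\|_p\|g\|_p.$$
For $\lambda\ge M$, let $U_\lambda^-$ and $U_\lambda^+$ be associated by Lemma \ref{sub} to the functions $\sigma^{-\alpha}\chi_M(\sigma)q_-(\lambda\sigma)$ and $\sigma^{-\alpha}\chi_M(\sigma)\overline{q_+(\lambda\sigma)}$ respectively. Since $f_\lambda$ is real, $\lambda^\alpha V_\lambda$ differs from
$$\tilde V_\lambda=U_\lambda^-(G)f_\lambda+\overline{U_\lambda^+(G)f_\lambda}$$
by $O(\lambda^{-N})$ in $L^p$. Because $p\alpha_p=(d-1)(1-\frac p2)$, this gives
\begin{equation}\label{upper}
\lambda\,\|\lambda^{\frac{d-1}2}\tilde V_\lambda\|_p^p\le C\lambda^{p(\alpha-\alpha_p)}\|\psi\|_p^p\|g\|_p^p+o(1).
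\end{equation}

Fix a regular $x$. By Lemma \ref{far}, at $|u|=\upsilon(\theta)+v/\lambda$ we have
$$\lambda^{\frac{d-1}2}\tilde V_\lambda(x,u)\longrightarrow c\,\theta^\alpha P^M_{x,\theta}(v),$$
where $P^M_{x,\theta}$ is defined like $P_{x,\theta}$, with $\beta(t)\chi_M(t/\theta)$ in place of $\beta(t)$. For each $R$ the shells $\big||u|-\upsilon(\theta)\big|\le R/\lambda$, $\theta\in\Theta(x)$, are disjoint when $\lambda$ is large. Fatou's lemma, followed by $R\to\infty$, yields
$$\liminf_{\lambda\to\infty}\lambda\int|\lambda^{\frac{d-1}2}\tilde V_\lambda(x,u)|^pdu\gtrsim\sum_{\theta\in\Theta(x)}\theta^{\alpha p}\upsilon(\theta)^{m-1}\|P^M_{x,\theta}\|_p^p.$$
Integrate in $x$ and use Fatou's lemma and \eqref{upper}. Then let $M\to\infty$, noting that $P_{x,\theta}^M=P_{x,\theta}$ for large $M$. If $\alpha=\alpha_p$ we obtain \eqref{test}. If $\alpha<\alpha_p$ we find that the left side of \eqref{test} vanishes. This contradicts \eqref{Ph}, because $h_{x,\theta}\neq0$ when $\beta\ne0$ and $\hat\psi(0)\ne0$, the function $\hat\psi$ being analytic. Proposition \ref{nec} and Theorem \ref{B} are proved.

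\begin{thebibliography}{99}

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \textit{Interpolation Spaces}, Springer (1976).

\bibitem{CF} A. C\'ordoba and C. Fefferman, \textit{Wave packets and Fourier integral operators}, Comm. Partial Differential Equations 3 (1978), 979--1005.

\bibitem{FS} C. Fefferman and E. M. Stein, \textit{$H^p$ spaces of several variables}, Acta Math. 129 (1972), 137--193.

\bibitem{Fo} G. B. Folland, \textit{Harmonic Analysis in Phase Space}, Princeton University Press (1989).

\bibitem{Hu} A. Hulanicki, \textit{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. 78 (1984), 253--266.

\bibitem{JT} K. Jotsaroop and S. Thangavelu, \textit{$L^p$ estimates for the wave equation associated to the Grushin operator}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 13 (2014), 775--794.

\bibitem{MM1} A. Martini and D. M\"uller, \textit{A sharp multiplier theorem for Grushin operators in arbitrary dimensions}, Rev. Mat. Iberoam. 30 (2014), 1265--1280.

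\bibitem{MM2} A. Martini and D. M\"uller, \textit{An FIO-based approach to $L^p$-bounds for the wave equation on $2$-step Carnot groups: the case of M\'etivier groups}, arXiv:2406.04315.

\bibitem{MMN} A. Martini, D. M\"uller and S. Nicolussi Golo, \textit{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. 25 (2023), 785--843.

\bibitem{MSi} A. Martini and A. Sikora, \textit{Weighted Plancherel estimates and sharp spectral multipliers for the Grushin operators}, Math. Res. Lett. 19 (2012), 1075--1088.

\bibitem{Me} R. Meyer, \textit{$L^p$-estimates for the wave equation associated to the Gru\v{s}in operator}, Dissertation, Kiel (2006), arXiv:0709.2188.

\bibitem{Mi} A. Miyachi, \textit{On some estimates for the wave equation in $L^p$ and $H^p$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980), 331--354.

\bibitem{MSe} D. M\"uller and A. Seeger, \textit{Sharp $L^p$ bounds for the wave equation on groups of Heisenberg type}, Anal. PDE 8 (2015), 1051--1100.

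\bibitem{MSt} D. M\"uller and E. M. Stein, \textit{$L^p$-estimates for the wave equation on the Heisenberg group}, Rev. Mat. Iberoam. 15 (1999), 297--334.

\bibitem{Pe} J. Peral, \textit{$L^p$ estimates for the wave equation}, J. Funct. Anal. 36 (1980), 114--145.

\bibitem{SSS} A. Seeger, C. D. Sogge and E. M. Stein, \textit{Regularity properties of Fourier integral operators}, Ann. of Math. 134 (1991), 231--251.

\bibitem{So} C. D. Sogge, \textit{Fourier Integrals in Classical Analysis}, Cambridge University Press (1993).

\bibitem{St} E. M. Stein, \textit{Harmonic Analysis}, Princeton University Press (1993).

\end{thebibliography}
\end{document}
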